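\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\by}{\mathbf y}
\newcommand{\cE}{\mathcal E}
\newcommand{\tO}{\tilde O}

\begin{document}

\title{Lazy Sparsification and Deterministic Augmenting Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a maximum flow in a directed graph with integer capacities by augmenting paths in $\tO(m+nF)$ time, where $F$ is the flow value. This removes the randomization, the $n^{o(1)}$ factor, and the restriction to unit capacities from a theorem of Li (2026). It also derandomizes the bound of Karger and Levine for undirected graphs. The running time is near-linear for all $F=\tO(m/n)$, a range that was previously covered in near-linear time only by randomized algorithms.

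No deterministic near-linear time construction of cut sparsifiers is known, and we do not give one. We use a \emph{lazy} sparsifier, which promises only to preserve degrees and is repaired whenever the search for a path runs into a cut that it misrepresents. A counting argument about matchings shows that all repairs together take near-linear time. The proof is self-contained, and the only data structures it assumes are lists and search trees.
\end{abstract}

\section{Introduction}

The maximum flow problem asks how much flow can be sent from a source $s$ to a sink $t$ in a directed graph with $n$ vertices, $m$ arcs, and integer capacities. If the answer is $F$, then the method of Ford and Fulkerson~\cite{FF56} needs at most $F$ augmenting paths and finds each in $O(m)$ time. Karger and Levine~\cite{KL15} showed that on undirected graphs, random sampling lowers the total time to $\tO(m+nF)$.\footnote{Throughout, $\tO(\cdot)$ hides a fixed power of $\log(nC)$, where $C$ is the sum of the capacities.} Li~\cite{Li26} recently carried this approach over to directed, uncapacitated graphs, with a randomized algorithm that takes $(m+nF)\cdot n^{o(1)}$ time.

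Continuous methods have gone further. Chen et al.~\cite{CKL25} obtained $m^{1+o(1)}$ time, and Wice~\cite{Wic26} has now obtained $\tO(m)$ expected time. Without randomness, however, the best general bound we know of is $m\cdot e^{O((\log m)^{5/6}\log\log m)}$, due to van den Brand et al.~\cite{BCK23,BCK24}. In particular, the bound of Karger and Levine has not been matched deterministically, even on undirected graphs. We match it on all directed graphs.

\begin{theorem}\label{thm:main}
In a directed graph with integer capacities, a maximum flow can be computed deterministically, one augmenting path at a time, in $\tO(m+nF)$ total time, where $F$ is its value.
\end{theorem}

For unit capacities, standard bounds on $F$ give the following.

\begin{corollary}\label{cor:main}
On directed, uncapacitated graphs, deterministic augmenting path algorithms compute
\begin{enumerate}
\item a maximum flow in $\tO(m\sqrt n)$ time, and in $\tO(n^2)$ time if there are no parallel arcs;
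\item a maximum flow in $\tO(m)$ time if $s$ or $t$ has degree $\tO(m/n)$;
\item maximum flows from $s$ to each of the other vertices in $\tO(mn)$ total time.
\end{enumerate}
\end{corollary}

\Cref{thm:main} improves on the deterministic bound of~\cite{BCK24} whenever $F\le(m/n)\cdot e^{(\log m)^{5/6}}$, and it is near-linear whenever $F=\tO(m/n)$. It does not give a deterministic $\tO(m)$ bound for all $F$, which remains open.

For algorithms that list their augmenting paths arc by arc, the term $nF$ cannot be avoided on capacitated graphs. This is the flow decomposition barrier~\cite{GR98}. Let $s$ begin a path of $n/2$ arcs of capacity $F$, whose last vertex reaches $t$ through a bipartite graph with $F$ arcs of capacity one. Then every augmenting path has more than $n/2$ arcs and carries at most one unit.

\subsection{Our Techniques}

We start from the balancing weights of Li~\cite{Li26}. Each vertex has a potential, and an arc is light if it climbs far in potential. If a set $S$ has much more weight entering it than leaving it, then raising the potentials in $S$ decreases a convex energy. The energy starts at $\tO(m)$, and each augmenting path adds only $\tO(n)$. Li uses a dynamic data structure from~\cite{BCK24} to balance every cut, and then samples a sparse subgraph with the help of a dynamic expander decomposition. Both steps lose a factor $n^{o(1)}$, and the second is randomized.

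Both steps also do more than is needed. A search from $s$ only ever has to cross one cut, namely the boundary of the set $S$ that it has reached so far. We therefore divide the arcs into clusters of nearly equal weight and treat each cluster as if it were an expander, without checking. The \emph{imbalance} of $S$ in a cluster, that is, the number of arcs leaving minus the number entering, is a sum of vertex degrees and is easy to maintain. If it is sufficiently negative in every cluster that $S$ divides, then we raise $S$, and the drop in energy pays for updating the weights. Otherwise, some cluster either has many arcs leaving $S$ or has a sparse cut at $S$. In the first case the search can advance, and in the second we split the cluster.

The difficulty is to find the arcs leaving $S$ without sampling. We keep a sparse weighted subgraph $H$ with approximately the same degrees as the cluster, and hence approximately the same imbalances. If the imbalance is not very negative and $H$ has few arcs leaving $S$, then $H$ also has few arcs entering $S$. So whenever the search is stuck, it has found a cut that is sparse in $H$ \emph{in both directions}. We then scan that cut in the actual cluster. If it is not sparse there, we \emph{pin} a large matching across it into $H$ and unpin the few older arcs that cross it. The number of pinned arcs goes up. Yet every subgraph of the pinned arcs can be disconnected by removing a matching, so there are only logarithmically many pinned arcs per vertex. This bounds the total cost of the scans.

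One more issue arises because every augmenting path is made of arcs of $H$, and replacing an arc of $H$ is expensive. We let the search use a cluster only when it can advance across many arcs at once. Each path then contains only polylogarithmically many arcs from each cluster.

\subsection{Related Work}

Balanced directed graphs were studied by Ene et al.~\cite{EMPS16}. The weights, the energy, and the telescoping bound for an augmenting path that we use are due to Li~\cite{Li26}. We take the capacitated form of the weights and energy from Li and Wice~\cite{LW26}, who use it to compute maximum flows in $m^{1+o(1)}$ time. Karger and Levine~\cite{KL98} gave a deterministic $\tO(m+nF^{3/2})$ algorithm for undirected, uncapacitated graphs. On dense graphs, combinatorial algorithms achieve $n^{2+o(1)}$ time for bipartite matching~\cite{CK24}, maximum flow~\cite{BBST24}, and minimum-cost flow~\cite{HJS26}. Bernstein et al.~\cite{BBL25} improve the maximum flow bound to $\tO(n^2)$. Their algorithm is randomized for arc capacities and deterministic for vertex capacities.

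Known deterministic algorithms for expander decomposition and sparsification lose factors of $n^{o(1)}$ or more~\cite{CGL20,LV26}, which is why we avoid them. Adding a matching across an arbitrary sparse cut is the idea behind the cut-matching game of Khandekar, Khot, Orecchia, and Vishnoi~\cite{KKOV07}. In our setting the search supplies the cut. We replace their entropy argument by an elementary count for graphs that decompose along matchings, which goes back to Graham~\cite{Gra70}. We also use the logarithmic method of Bentley and Saxe~\cite{BS80}, local minimization of a quadratic potential as in Awerbuch and Leighton~\cite{AL93}, and greedy load balancing with reassignment in the spirit of Awerbuch et al.~\cite{AAPW01}.

\subsection{Preliminaries}

The input graph may have parallel arcs, and an undirected edge is modeled by two opposite arcs. We remove loops, arcs of capacity zero, and isolated vertices, so $n\le2m$. (If $s$ or $t$ is isolated, then $F=0$.) Let $C$ be the sum of the capacities, so that $m,F\le C$. We fix
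\[ L=\lceil\log_2(4nC)\rceil,\qquad \phi=\frac1{48L^2},\qquad M=(6nC)^2 .\]
Thus $\tO(\cdot)$ hides a factor $L^{O(1)}$. We make no attempt to optimize the exponent.

We store the \emph{residual graph} as a multigraph with positive integer capacities $c$, initially equal to the input. To \emph{augment} along a simple path from $s$ to $t$, we lower the capacity of each arc $(u,v)$ on the path by one, drop the arc if its capacity becomes zero, and add a new arc $(v,u)$ of capacity one. At any time, we may \emph{merge} two parallel arcs into one by adding their capacities. Both operations preserve the total capacity, so there are always at most $C$ arcs, each of capacity at most $C$. The net flow from $u$ to $v$ is the decrease in the total capacity from $u$ to $v$, and the flow is maximum exactly when the residual graph has no path from $s$ to $t$.

For a set $Z$ of vertices in a directed multigraph, let $\partial^+Z$ and $\partial^-Z$ be the arcs leaving and entering $Z$, and let $\partial Z$ be their union. The \emph{imbalance} of $Z$ is
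\[ g(Z)=|\partial^+Z|-|\partial^-Z|=\sum_{v\in Z}\big(\deg^+(v)-\deg^-(v)\big). \]
It counts arcs and ignores capacities. We add a subscript when the graph is not clear from context.

\section{Balancing Weights}\label{sec:weights}

This section defines the weights and explains how the residual arcs are organized by weight. The algorithm maintains a potential $\by:V\to[0,M]$. Following~\cite{Li26,LW26}, a residual arc $e=(u,v)$ has weight
\[ w(e)=\frac1{\max\{\by(v)-\by(u),\,0\}+1/c(e)}\in\Big[\frac1{M+1},\,C\Big]. \]
Let $\epsilon=1/L^{O(1)}$ be a power of two, to be fixed in \Cref{sec:algorithm}. The \emph{rounded weight} of $e$ is the largest number $\bar w\le w(e)$ of the form $2^j(1+i\epsilon)$, where $i,j$ are integers and $0\le i<1/\epsilon$. It satisfies $\bar w\le w(e)\le(1+\epsilon)\bar w$ and takes one of $O(L/\epsilon)$ values.

A \emph{group} is a set of residual arcs, no two of them parallel, that have the same rounded weight $\bar w$ when the group is created. A group may later lose arcs, but it never gains any, and its value $\bar w$ stays fixed. To make its degrees uniform, we split its vertices.

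\begin{definition}[Port graph]
A \emph{port graph} with degree bound $D$ is a directed bipartite graph without parallel arcs whose vertices, called \emph{ports}, have degree at most $D$. Each port is either a \emph{tail port} or a \emph{head port}, and each arc goes from a tail port to a head port.
\end{definition}

When a group $X$ is created with $m_X\ge1$ arcs, we set $D=\lceil m_X/n\rceil$. Each vertex distributes its outgoing arcs in $X$ among as few tail ports as possible, at most $D$ per port, and likewise distributes its incoming arcs among head ports. We identify $X$ with the resulting port graph.

\begin{lemma}\label{lem:ports}
The number $N$ of ports of a group $X$ satisfies $N\le4n\le2^L$ and $DN\le6m_X$.
\end{lemma}
\begin{proof}
We have $N\le2n+2m_X/D\le4n$. If $D=1$, then $DN=2m_X$. Otherwise $m_X>n$, so $D\le2m_X/n$ and $DN\le2nD+2m_X\le6m_X$.
\end{proof}

\subsection{Maintaining the Groups}

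Every residual arc either belongs to one group or is \emph{pending}. The groups are arranged in \emph{batches} $E_0,\ldots,E_{L-1}$, and $|E_i|$ denotes the number of arcs currently in the groups of batch $i$.

To \emph{insert} a pending arc $e$, find the least $i$ with $1+|E_0|+\cdots+|E_i|\le2^i$. It exists because $C\le2^{L-1}$. Destroy all groups in batches $0,\ldots,i$, collect their arcs together with $e$, and merge any parallel arcs among them. Then form one new group for each current rounded weight that occurs, and place these groups in batch $i$.

\begin{lemma}\label{lem:groups}
At any time, there are $\tO(1)$ groups with $\tO(n)$ ports in total. The groups created by the first $I$ insertions satisfy $\sum_Xm_X\le2LI$, and forming them takes $\tO(I)$ time.
\end{lemma}
\begin{proof}
Each batch has $O(L/\epsilon)$ groups, so the first claim follows from \Cref{lem:ports}. For the second, give each inserted arc $L$ credits, and require an arc in batch $i$ to hold $L-1-i$ of them. An insertion collects at most $2^i$ arcs. By the minimality of $i$, more than $2^{i-1}$ of them were not already in batch $i$, and each of these releases a credit. Hence at most $2LI$ arcs are collected in total.
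\end{proof}

\section{Maximum Flow Algorithm}\label{sec:algorithm}

We now describe the algorithm. Each group is stored in the following data structure, which we construct in \Cref{sec:sparsifier}.

\begin{restatable}[Lazy sparsifier with threshold $\theta$]{definition}{SparsifierDefinition}
Let $X$ be a port graph with $N\le2^L$ ports and degree bound $D$. A lazy sparsifier maintains a partition of the ports into \emph{clusters} such that every remaining arc has both ends in the same cluster. It starts from a single cluster, and the partition changes only by splitting a set off a cluster. It supports the following operations:
\begin{itemize}
\item $\textsc{DeleteArc}(e)$: deletes the arc $e$.
\item $\textsc{Isolate}(p)$: given a port $p$ that is not alone in its cluster, deletes the arcs at $p$ and splits off $\{p\}$.
\item $\textsc{Query}(R,Z)$: here $R$ is a subset of a cluster $B$, and $Z$ is one of $R$ and $B\setminus R$. The caller lists only $Z$, says which of the two it is, and promises that
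\[ 0<|Z|\le\tfrac23|B|\qquad\text{and}\qquad g(R)>-\theta D|Z|. \]
The query either \emph{succeeds} and returns arcs of $\partial^+R$ with at least $\theta|Z|/3$ distinct head ports, or it \emph{fails}.
\end{itemize}
During initialization and during any operation other than a successful query, the data structure may also split clusters and \emph{discard} arcs on its own. It reports all such changes.
\end{restatable}

\begin{restatable}{theorem}{SparsifierTheorem}\label{thm:sparsifier}
There is a deterministic lazy sparsifier whose threshold $\theta\le1$ depends only on $L$ and satisfies $1/\theta=L^{O(1)}$, with the following guarantees.
\begin{enumerate}
\item[(a)] The sets split off have total size at most $2LN$. Between operations, each cluster has either one port or more than $\phi D$ ports.
\item[(b)] At most $2\phi LDN$ arcs are discarded.
\item[(c)] A successful query takes $\tO(|Z|)$ time. Initialization and all other operations, including all failed queries, take $\tO(D(N+k))$ time in total, where $k$ is the number of calls to \textsc{DeleteArc}.
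\end{enumerate}
\end{restatable}

Let $\epsilon$ be the largest power of two that is at most $\theta/12$. The algorithm starts with $\by=0$ and with all arcs pending, and performs a sequence of \emph{searches}. Each search begins with $S=\{s\}$ and adds vertices to $S$. Potentials and groups carry over from one search to the next. Any arc that a sparsifier deletes or discards becomes pending.

A port is \emph{reached} if its vertex is in $S$. For a cluster $B$, let $R_B$ be its set of reached ports. One of the two sides $R_B$ and $B\setminus R_B$ is designated \emph{active} and is denoted by $Z_B$. When a search begins or a group is created, we designate the reached side. When a cluster splits, both parts inherit its designation. Whenever $|Z_B|>\frac23|B|$, we immediately switch to the other side. In particular, a port that is alone in its cluster is not active. A cluster $B$ in a group with degree bound $D$ is \emph{steep} if
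\[ g(R_B)\le-\theta D|Z_B| .\]
If $Z_B=\emptyset$, then both sides vanish and $B$ is steep. So for a cluster that is not steep, $(R_B,Z_B)$ is a valid query.

Finally, every port has a \emph{clock}, which is set to zero when its group is created and is never reset. The \emph{limit} of the clock is the largest power of two that is at most $\epsilon/\bar w$, where $\bar w$ is the rounded weight of the group.

As long as $t\notin S$ and $\by(s)<M$, the search performs the first of the following steps that applies.
\begin{enumerate}
\item If some arc is pending, insert it.
\item If the clock of a port $p$ is at its limit and $p$ is not alone in its cluster, call $\textsc{Isolate}(p)$.
\item If some cluster $B$ is not steep, call $\textsc{Query}(R_B,Z_B)$. On success, add the head vertices of the returned arcs to $S$, and record for each of them one returned arc entering it as its \emph{parent arc}.
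\item Increase the potentials of all vertices in $S$ and the clocks of all active ports at unit rate, until one of these clocks reaches its limit or $\by(s)=M$.
\end{enumerate}
If a parent arc is merged with another arc, the merged arc takes its place.

If $t$ enters $S$, then the parent arcs give a simple path from $s$ to $t$. We go through its arcs and call \textsc{DeleteArc} on each one that is still in a group. We then augment along the path, leaving the changed arcs and the new reverse arcs pending. This ends the search, and the next one begins. If instead $\by(s)$ reaches $M$, the algorithm stops and returns the current flow.

Step~4 always raises $s$ and never raises $t$. Therefore
\begin{equation}\label{eq:range}
0=\by(t)\le\by(v)\le\by(s)\le M\qquad\text{for all }v\in V.
\end{equation}
There are at most $F$ augmentations and $F+1$ searches. All bounds below hold for every finite prefix of the execution, so they also show that the algorithm terminates.

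\subsection{Stability}

We first check that the clocks keep the rounded weights accurate.

\begin{lemma}[Stability]\label{lem:stability}
While an arc $e$ belongs to a group with rounded weight $\bar w$, we have $|w(e)-\bar w|\le4\epsilon\bar w$.
\end{lemma}
\begin{proof}
The capacity of $e=(u,v)$ does not change while it is in the group. The difference $\by(v)-\by(u)$ changes only in Step~4, at unit rate, and only if exactly one of $u,v$ is in $S$. In that case the two ports of $e$ lie on opposite sides of one cluster, so one of them is active. Since no clock passes its limit, $\by(v)-\by(u)$ has changed by at most $2\epsilon/\bar w$ since the group was created, and hence so has $1/w(e)$. Initially $\bar w/w(e)\in[1-\epsilon,1]$, so now $\bar w/w(e)\in[1-3\epsilon,1+2\epsilon]$. The claim follows because $\epsilon\le1/12$.
\end{proof}

\subsection{Energy Bounds}

As in~\cite{Li26,LW26}, the \emph{energy} of a residual arc $e=(u,v)$ is
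\begin{align*}
\cE(e)&=\int_{\by(v)-\by(u)}^M\frac{dx}{\max\{x,0\}+1/c(e)}\\
&=c(e)\max\{\by(u)-\by(v),0\}+\ln\frac{M+1/c(e)}{\max\{\by(v)-\by(u),0\}+1/c(e)} .
\end{align*}
We call the two summands the \emph{linear term} and the \emph{logarithmic term}. By~\eqref{eq:range}, the logarithmic term lies between $0$ and $\Lambda=\ln(MC+1)$. Let $\cE\ge0$ be the total energy of all residual arcs, pending or not. For a port $p$, write $\bar w_p$ and $D_p$ for the rounded weight and degree bound of its group.

\begin{lemma}[Energy decrease]\label{lem:decrease}
During Step~4, the total energy decreases at rate at least $\frac\theta2\sum_{p\textup{ active}}\bar w_pD_p$.
\end{lemma}
\begin{proof}
The energy of an arc $e$ increases at rate $w(e)$ if $e$ leaves $S$, decreases at rate $w(e)$ if $e$ enters $S$, and is constant otherwise. In Step~4 no arc is pending and every cluster is steep. Consider a cluster $B$. Its arcs leaving and entering $S$ are $\partial^+R_B$ and $\partial^-R_B$. Each has one end in $Z_B$, so there are at most $D|Z_B|$ of them. By \Cref{lem:stability}, their total energy changes at rate at most
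\[ \bar w\cdot g(R_B)+4\epsilon\bar w\cdot D|Z_B|\le-(\theta-4\epsilon)\,\bar wD|Z_B|\le-\frac\theta2\,\bar wD|Z_B| .\]
Now sum over all clusters.
\end{proof}

\begin{lemma}[Energy increase]\label{lem:increase}
The initial energy and all later increases add up to at most $\cE^*=(2m+3nF)\Lambda$.
\end{lemma}
\begin{proof}
The initial energy is at most $m\Lambda$. By \Cref{lem:decrease}, only merges and augmentations can increase it. A merge preserves the sum of the linear terms and adds at most $\Lambda$. There are at most $m+nF$ merges, since each reduces the number of arcs and each augmentation adds fewer than $n$ arcs.

In an augmentation, moving one unit of capacity from $(u,v)$ to $(v,u)$ changes the sum of the linear terms by
\[ \max\{\by(v)-\by(u),0\}-\max\{\by(u)-\by(v),0\}=\by(v)-\by(u). \]
Along the path these changes add up to $\by(t)-\by(s)\le0$. Fewer than $2n$ logarithmic terms are changed or created, and they add at most $2n\Lambda$.
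\end{proof}

These two lemmas give both correctness and a bound on the number of weight updates. Neither requires the residual graph to be strongly connected.

\begin{lemma}[Correctness]\label{lem:correct}
If $\by(s)=M$, then the current flow is maximum.
\end{lemma}
\begin{proof}
Suppose that the residual graph has a path from $s$ to $t$. Its capacities are at least one, so its linear terms add up to at least $\by(s)-\by(t)=M$. On the other hand, $\cE\le\cE^*\le5nC\cdot3\ln(6nC)<(6nC)^2=M$, a contradiction.
\end{proof}

\begin{lemma}[Insertions]\label{lem:insertions}
The number of insertions is $\tO(m+nF)$. Consequently, $\sum_Xm_X=\tO(m+nF)$, where the sum is over all groups ever created.
\end{lemma}
\begin{proof}
Let $I$ be the number of insertions so far. We count the ways in which an arc becomes pending. There are $m$ initial arcs, and augmentations account for at most $2nF$ more.

A call to $\textsc{Isolate}(p)$ deletes at most $D_p$ arcs. Before the call, the clock of $p$ has run for at least $\epsilon/(2\bar w_p)$ time, so the term of $p$ in \Cref{lem:decrease} accounts for an energy decrease of at least $\theta\epsilon D_p/4$. The total decrease is at most $\cE^*$. Hence these calls delete at most $4\cE^*/(\theta\epsilon)$ arcs.

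Finally, by \Cref{thm:sparsifier}(b) and \Cref{lem:ports,lem:groups}, the number of discarded arcs is at most $\sum_X12\phi Lm_X\le24\phi L^2I=I/2$. Altogether,
\[ I\le m+2nF+\frac{4\cE^*}{\theta\epsilon}+\frac I2, \]
which gives $I=\tO(m+nF)$. The second claim follows from \Cref{lem:groups}.
\end{proof}

\subsection{Running Time}

A call to \textsc{DeleteArc} costs $\tO(D)$ amortized time, so we could not afford $n$ such calls in a dense group for every path. The next lemma shows that there are far fewer. For a group $X$, let $j_X$ be the number of searches at whose start $X$ exists.

\begin{lemma}[Few deletions]\label{lem:deletions}
Let $X$ be a group with $N$ ports and degree bound $D$. The number $k$ of calls to \textsc{DeleteArc} on $X$ satisfies $Dk=\tO(m_X+j_XN)$.
\end{lemma}
\begin{proof}
The search in which $X$ is created makes at most $\min\{n,m_X\}$ calls, and $D\cdot\min\{n,m_X\}\le2m_X$.

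Consider a later search. An arc that is in $X$ at the end of the search has been in $X$ throughout it. So if this arc is on the augmenting path, it was returned by a successful query to $X$. The arcs returned by one query all go from the current set $S$ to its complement, so the parent arcs along the path come from distinct queries. It therefore suffices to count successful queries to $X$ in these $j_X$ searches.

Fix a search and a cluster $B$, where we regard a split as replacing a cluster by two new ones. When $B$ is queried, both of its sides are non-empty. A success increases $|R_B|$ by at least $\frac\theta3\min\{|R_B|,|B\setminus R_B|\}$. Thus it either multiplies $|R_B|$ by at least $1+\theta/3$ or multiplies $|B\setminus R_B|$ by at most $1-\theta/3$, which can happen only $O(L/\theta)$ times.

By \Cref{thm:sparsifier}(a), at most $N/(\phi D)$ clusters have more than one port at the start of a search. Splits create fewer than $2N$ clusters over the lifetime of $X$. Hence there are $\tO(j_XN/D+N)$ successful queries in these searches. Multiplying by $D$ and using $DN\le6m_X$ completes the proof.
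\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
Correctness is \Cref{lem:correct}. Let $N_X$ be the number of ports of $X$. By \Cref{lem:groups,lem:insertions},
\begin{equation}\label{eq:budget}
\sum_X\big(m_X+(j_X+1)N_X\big)=\tO\big(m+n(F+1)\big)=\tO(m+nF).
\end{equation}
The time to form the groups is within this bound. By \Cref{thm:sparsifier}(c) and \Cref{lem:ports,lem:deletions}, so is the time for all sparsifier operations other than successful queries. A successful query takes $\tO(1)$ time per newly reached port, and each port becomes reached at most once per search, so~\eqref{eq:budget} covers these queries as well.

It remains to implement the bookkeeping. Each vertex has a list of its ports. Each cluster stores its two sides as lists, their sizes, and the value $g(R_B)$, and we keep a list of the clusters that are not steep. For a vertex in $S$, we store its potential as an offset from $\by(s)$. For an active port, we store the value of $\by(s)$ at which its clock will reach the limit, and we keep these values in a search tree. Step~4 then takes $\tO(1)$ time, and each execution except the last is followed by a call to \textsc{Isolate}. All limits are powers of two and are at least $\epsilon/(2C)$, so all potentials and clocks have $O(L)$ bits.

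Updating this information takes $\tO(1)$ time for each arc that leaves a group. It also takes $\tO(1)$ time for each port that is created, destroyed, reached, split off, or reinitialized at the start of a search. By \Cref{thm:sparsifier}(a), all of this is covered by~\eqref{eq:budget}. Switching the active side of a cluster $B$ takes $\tO(|B|)$ time and reduces the number of active ports by more than $|B|/3$. Apart from switches, a port becomes active only when it is created, reached, or reinitialized, so the switches are covered too.
\end{proof}

\begin{proof}[Proof of \Cref{cor:main}]
For the first bound we proceed as in~\cite{Li26}. We run $\lceil\sqrt n\rceil$ rounds of blocking flow, each in $O(m)$ time, after which at most $m/\sqrt n$ units of flow remain to be sent~\cite{Din70,ET75}. Then we apply \Cref{thm:main} to the residual graph. The other bounds follow from $F\le\min\{\deg^+(s),\deg^-(t)\}$. This is less than $n$ if there are no parallel arcs, and its sum over all sinks $t$ is at most $m$.
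\end{proof}

\section{Lazy Sparsification}\label{sec:sparsifier}

We now construct the lazy sparsifier. Recall the guarantees that we need.

\SparsifierTheorem*

We use the integer parameters
\[ P=\frac{4L}\phi,\qquad Q=\frac{4P}\phi,\qquad A=17QL,\qquad \tau=\frac{20L}\phi,\qquad W=\frac{64\tau}\phi,\qquad K=\frac{5AW}\phi, \]
all of which are $L^{O(1)}$, and we set $\theta=\tau/K$.

The data structure maintains a multigraph $H$ consisting of copies of the current arcs of $X$. It is initially empty. There are two kinds of copies. A \emph{pin} is a set of $W$ copies of one arc, which are created and removed together. Every other copy is \emph{free}. The pins record the cuts on which queries have failed, and the free copies keep the degrees of $H$ close to $K/D$ times those of $X$. When an arc leaves $X$, its pins and free copies are removed.

Clusters change only through the procedure $\textsc{Split}(Z)$. It takes a non-empty subset $Z$ of a cluster $B$ with $|Z|\le\frac23|B|$, removes the arcs $\partial_XZ$, and makes $Z$ a new cluster. We call $Z$ \emph{sparse} if $|\partial_XZ|\le\phi D|Z|$. The operation $\textsc{Isolate}(p)$ calls $\textsc{Split}(\{p\})$. Every other call will be on a sparse set, and the arcs removed by those calls are the discarded arcs.

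Each time a port is split off, its cluster shrinks by a factor of at least $3/2$. Hence
\begin{equation}\label{eq:splits}
\sum_{\textsc{Split}(Z)}|Z|\le N\log_{3/2}N\le2LN,
\end{equation}
and at most $2\phi LDN$ arcs are discarded. This proves~(b) and the first part of~(a).

\subsection{Pins}

One end of each pin is its \emph{owner} and the other is its \emph{target}. The \emph{load} of a port is the number of current pins whose target it is. Each pin also stores the set of \emph{candidates} from which its target was chosen. This set is not updated when arcs leave $X$.

We will choose targets of minimum load. The following rule removes a pin once that choice has become outdated. Every port counts how many pins with it as their target have been removed, for any reason. Whenever this count reaches a multiple of $4Q$, the port is \emph{crossed off} in the candidate sets of all current pins. A pin \emph{expires}, and is removed, once more than half of its candidates are crossed off. After any removal, we process expirations until none is due.

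Pins are created only by $\textsc{Repair}(Z)$, which we call only on sets satisfying
\begin{equation}\label{eq:repair}
|\partial_XZ|>\phi D|Z|\qquad\text{and}\qquad|\partial_HZ|\le4\tau|Z|.
\end{equation}
It performs two steps.
\begin{enumerate}
\item Remove all pins with exactly one end in $Z$, and process the resulting expirations.
\item Go through the ports $p\in Z$ that own fewer than $P$ pins. Let $T$ be the set of current neighbors of $p$ that lie outside $Z$ and have not yet been chosen as targets in this call. If $|T|\ge\phi D/4$, create a pin with owner $p$ and candidate set $T$, whose target is a port of minimum load in $T$.
\end{enumerate}
The pins created by one call form a matching between $Z$ and its complement.

\begin{lemma}[Pins are sparse]\label{lem:density}
At any time, a set $Y$ of ports contains both ends of at most $L|Y|$ pins.
\end{lemma}
\begin{proof}
We prove the bound $|Y|\log_2|Y|$ for non-empty $Y$ by induction on $|Y|$. Suppose that some pin lies inside $Y$, and let $\textsc{Repair}(Z)$ be the latest call that created one of the current pins inside $Y$. Then $Y\cap Z$ and $Y\setminus Z$ are both non-empty. Let their sizes be $a\le b$, in some order. That call removed all older pins between the two sets, and no pin inside $Y$ comes from a later call. So the pins between them form a matching, and there are at most $a$ of them. By induction, the number of pins inside $Y$ is at most
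\[ a\log_2a+b\log_2b+a=a\log_2(2a)+b\log_2b\le|Y|\log_2|Y|. \qedhere\]
\end{proof}

\begin{lemma}[Repairs make progress]\label{lem:progress}
A call to $\textsc{Repair}(Z)$ creates at least $\phi|Z|/4$ pins. Apart from expirations, it removes at most $\phi|Z|/16$ pins.
\end{lemma}
\begin{proof}
By~\eqref{eq:repair}, at most $4\tau|Z|/W=\phi|Z|/16$ pins have exactly one end in $Z$. Once they are removed, every pin owned by a port of $Z$ lies inside $Z$. By \Cref{lem:density}, at most $L|Z|/P=\phi|Z|/4$ ports of $Z$ then own $P$ pins, and these ports are incident to at most $\phi D|Z|/4$ arcs.

Suppose that the call creates $a$ pins. Their ends are incident to at most $2aD$ arcs. Every arc of $\partial_XZ$ not counted so far joins a port $p\in Z$ whose set $T$ was too small to a member of that set. There are at most $\phi D|Z|/4$ such arcs. Therefore $\phi D|Z|<|\partial_XZ|\le\phi D|Z|/2+2aD$, which gives $a\ge\phi|Z|/4$.
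\end{proof}

\begin{lemma}[Load balancing]\label{lem:load}
At any time, at most half of all pin removals so far have been expirations, and every port is incident to at most $A$ pins.
\end{lemma}
\begin{proof}
Say that a pin with candidate set $T$ gives a \emph{share} of $1/|T|$ to each port in $T$. A port receives shares only from pins owned by its initial neighbors. It has at most $D$ of these, and each owns at most $P$ pins. So its total share from current pins is at most $DP\cdot4/(\phi D)=Q$.

After $r$ removals, ports have been crossed off at most $r/(4Q)$ times, and each time the affected shares add up to at most $Q$. A pin expires only after more than $1/2$ of its shares are affected. So there have been at most $r/2$ expirations.

Loads increase only when a pin is created, and at such a moment no expiration is due. Consider the state just after a creation. Let $n_j$ be the number of ports of load at least $j$. Define the \emph{rank} of a pin as the load of its target just before the pin was created. Fix $j\ge4Q$, and let $\rho$ be the number of current pins of rank at least $j$.

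The current pins with a given target, in order of creation, have ranks at least $0,1,2,\ldots$. Hence $\rho\ge4Q\cdot n_{j+4Q}$. On the other hand, consider a pin of rank at least $j$. All of its candidates had load at least $j$ when it was created. Those that are not crossed off have each lost fewer than $4Q$ pins since then, so they still have load at least $j-4Q$. The pin thus gives a total share of at least $1/2$ to ports of load at least $j-4Q$, and so $\rho\le2Q\cdot n_{j-4Q}$.

It follows that $n_{j+4Q}\le n_{j-4Q}/2$. Since $n_0=N\le2^L$, all loads are less than $8Q(L+1)\le16QL$. A port also owns at most $P\le QL$ pins, for a total of at most $A$.
\end{proof}

Together, the three lemmas bound the total size of all repairs.

\begin{lemma}[Total size of repairs]\label{lem:repairs}
The number of pins ever created is $\tO(N+k)$, and $\sum_{\textsc{Repair}(Z)}|Z|=\tO(N+k)$.
\end{lemma}
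\begin{proof}
Let $a$ be the number of pins created up to the end of some repair, and let $d$ be the number of pins removed by then because their arc left $X$. By \Cref{lem:load} and~\eqref{eq:splits}, we have $d\le A(2LN+k)$. By \Cref{lem:progress}, at most $a/4+d$ removals were not expirations. By \Cref{lem:load}, there were at most $a/2+2d$ removals in all. By \Cref{lem:density}, at most $LN$ pins remain. Thus $a\le LN+a/2+2d$, so $a=\tO(N+k)$. Finally, \Cref{lem:progress} gives $\sum|Z|\le4a/\phi$.
\end{proof}

\subsection{Free Copies}

We next adjust the degrees of $H$. Define the \emph{quota} and the \emph{excess} of a port $p$ by
\[ b(p)=\Big\lfloor\frac KD\deg_X(p)\Big\rfloor\in[0,K]\qquad\text{and}\qquad z(p)=\deg_H(p)-b(p). \]
Let $\pi(p)=z(p)$ for tail ports and $\pi(p)=-z(p)$ for head ports. The imbalance of a set of ports is the total degree of its tail ports minus that of its head ports. So every set $Z$ of ports satisfies
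\begin{equation}\label{eq:imbalance}
\bigg|g_H(Z)-\frac KDg_X(Z)-\sum_{p\in Z}\pi(p)\bigg|\le|Z|.
\end{equation}

At initialization, and at the end of every operation other than a successful query, the data structure \emph{settles}. It repeatedly applies the first applicable rule below, until none applies.
\begin{enumerate}
\item[(R1)] If a cluster $B$ has $2\le|B|\le\phi D$, call $\textsc{Split}(\{p\})$ for some $p\in B$.
\item[(R2)] If an arc $(p,q)$ of $X$ has $z(p)+z(q)\le-2$, add a free copy of it to $H$.
\item[(R3)] If an arc $(p,q)$ with a free copy has $z(p)+z(q)\ge2$, remove one of its free copies.
\item[(R4)] If some port has $|z(p)|\ge\tau$, call $\textsc{Split}(Z)$ on the set $Z$ from \Cref{lem:ball} below.
\end{enumerate}
The set in~(R1) is sparse because $X$ has no parallel arcs. This rule ensures the second part of~(a).

Excesses are always at least $-K$. So~(R2) adds a copy at $p$ only when $z(p)\le K-2$, and hence only when $\deg_H(p)\le2K-2$. It follows that every port is incident to at most $2K$ free copies. By \Cref{lem:load}, it is also incident to at most $AW=\phi K/5$ pinned copies. In particular, at all times,
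\begin{equation}\label{eq:degree}
\deg_H(p)\le3K\qquad\text{and}\qquad|z(p)|\le3K.
\end{equation}

The next lemma shows that only a sparse cut can prevent the local rules from removing a large excess.

\begin{lemma}\label{lem:ball}
Suppose that neither \textup{(R2)} nor \textup{(R3)} applies and that $\mu=\max_p|z(p)|\ge\tau$. Given a port $p$ attaining the maximum, we can find a non-empty sparse subset $Z$ of its cluster $B$, with $|Z|\le\frac23|B|$, in $O(D|Z|)$ time.
\end{lemma}
\begin{proof}
Reversing all arcs exchanges tail and head ports and negates $\pi$. It does not affect the rules or sparsity, so we may assume that $\pi(p)=\mu$.

Let $Z_0=\{p\}$. Obtain $Z_{i+1}$ from $Z_i$ by adding the tail ports of all arcs of $X$ entering $Z_i$ and the head ports of all free copies leaving $Z_i$. These sets stay inside $B$. Since~(R2) does not apply, every arc $(u,v)$ of $X$ has $\pi(u)\ge\pi(v)-1$. Since~(R3) does not apply, every free copy $(u,v)$ has $\pi(v)\ge\pi(u)-1$. Hence $\pi\ge\mu-i$ on $Z_i$.

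Let $\gamma=\phi/5$, let $r$ be the least index with $|Z_{r+1}|\le(1+\gamma)|Z_r|$, and take $Z=Z_r$. To find $Z$ we only scan arcs incident to $Z$. Since $2^{\gamma r}\le(1+\gamma)^r\le N\le2^L$, we have $r\le L/\gamma=\tau/4$. Thus $\pi\ge\frac34\mu$ on $Z$.

We first bound the size of $Z$. No arc enters or leaves $B$, so~\eqref{eq:imbalance} gives $\sum_{q\in B}\pi(q)\le|B|$. Hence
\[ \tfrac34\mu|Z|-\mu(|B|-|Z|)\le|B| .\]
Since $\mu\ge6$, this yields $|Z|\le\frac47(1+1/\mu)|B|\le\frac23|B|$.

It remains to show that $Z$ is sparse. The set $Z_{r+1}\setminus Z$ has at most $\gamma|Z|$ ports, and it contains an end of every arc of $X$ entering $Z$ and of every free copy leaving $Z$. So $|\partial_X^-Z|\le\gamma D|Z|$, and at most $2\gamma K|Z|$ free copies leave $Z$. At most $\gamma K|Z|$ pinned copies are incident to $Z$, so $g_H(Z)\le3\gamma K|Z|$. As $\pi\ge1$ on $Z$, inequality~\eqref{eq:imbalance} gives $g_X(Z)\le\frac DKg_H(Z)\le3\gamma D|Z|$. Therefore
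\[ |\partial_XZ|=g_X(Z)+2|\partial_X^-Z|\le5\gamma D|Z|=\phi D|Z|. \qedhere\]
\end{proof}

\subsection{Queries}

To answer $\textsc{Query}(R,Z)$, we first scan the copies in $H$ incident to $Z$. This takes $\tO(|Z|)$ time by~\eqref{eq:degree}. Note that $\partial R=\partial Z$ in both $X$ and $H$.

If $|\partial_H^+R|\ge\tau|Z|$, the query succeeds and returns the corresponding arcs of $X$. By~\eqref{eq:degree}, they have at least $\tau|Z|/(3K)=\theta|Z|/3$ distinct head ports, as required.

Otherwise the query fails, and we scan the arcs of $X$ incident to $Z$. We call $\textsc{Split}(Z)$ if $Z$ is sparse and $\textsc{Repair}(Z)$ if it is not, and then we settle. The following lemma shows that the repair satisfies~\eqref{eq:repair}.

\begin{lemma}\label{lem:failure}
If $\textsc{Query}(R,Z)$ fails, then $|\partial_HZ|\le4\tau|Z|$ at the time of the call.
\end{lemma}
\begin{proof}
The data structure is settled, so $|\pi(p)|\le\tau-1$ for every port. By~\eqref{eq:imbalance}, $|g_H(Z)-\frac KDg_X(Z)|\le\tau|Z|$. Replacing $Z$ by its complement in the cluster negates both imbalances, so $|g_H(R)-\frac KDg_X(R)|\le\tau|Z|$ as well. The promise $g_X(R)>-\theta D|Z|$ now gives
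\[ g_H(R)>-\theta K|Z|-\tau|Z|=-2\tau|Z| .\]
Since $|\partial_H^+R|<\tau|Z|$, we conclude that $|\partial_HZ|=2|\partial_H^+R|-g_H(R)<4\tau|Z|$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:sparsifier}]
Only the total time in~(c) remains to be bounded. Reading $X$ takes $O(DN)$ time. A call to $\textsc{Split}(Z)$ or $\textsc{Repair}(Z)$, together with the scan that precedes it, takes $\tO(D|Z|)$ time apart from the removal of pins. Each failed query makes such a call. By~\eqref{eq:splits} and \Cref{lem:repairs}, the total is $\tO(D(N+k))$. Each port keeps a list of the pins in whose candidate sets it is not yet crossed off. All crossing off and removal then takes $\tO(D)$ time per pin created, which is within the same bound.

To count applications of~(R2) and~(R3), let $\Phi=\sum_pz(p)^2$. Initially $\Phi\le K^2N$, and each application of either rule decreases $\Phi$ by at least $2$. The only other events that change an excess are the following:
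\begin{itemize}
\item the creation or removal of a pin, which happens $\tO(N+k)$ times by \Cref{lem:repairs};
\item the removal from $X$ of an arc that has free copies, which happens at most $k+4KLN$ times by~\eqref{eq:splits};
\item the decrease of a quota, which happens at most $KN$ times.
\end{itemize}
Each event affects at most two ports, so by~\eqref{eq:degree} it increases $\Phi$ by at most $18K^2$. Hence the two rules are applied $\tO(N+k)$ times, and excesses change $\tO(N+k)$ times in total.

To find applicable rules, we keep a queue of ports. It initially contains all ports, and a port is added whenever its excess changes. We remove a port from the queue and scan its at most $D$ arcs for an application of~(R2) or~(R3). If we apply one, both ends of the arc enter the queue. When the queue is empty, neither rule applies. For~(R1) we keep a list of the small clusters, and for~(R4) we keep the ports in a search tree ordered by $|z|$. All of this takes $\tO(D(N+k))$ time.
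\end{proof}

\section{Conclusion}

We close with three questions. The main one is whether maximum flow can be computed deterministically in $\tO(m)$ time for every value of $F$. Lazy sparsification reduces the number of arcs that a search examines, but each search may still visit every vertex. On capacitated graphs, going below $nF$ requires an algorithm that does not list its paths. On uncapacitated graphs there is no such barrier, and it would suffice to find each path in $\tO(m/F)$ amortized time.

Second, the power of the logarithm in \Cref{thm:main} is large, mostly because the threshold $\theta$ is small and the weights must be accurate to within $O(\theta)$. A lazy sparsifier with a larger threshold would improve it directly.

Finally, \Cref{thm:sparsifier} never certifies expansion, and it does no work on behalf of cuts that its user does not encounter. Several other deterministic graph algorithms lose a factor $n^{o(1)}$ through expander decomposition. It would be interesting to know which of them can be arranged to exhibit a sparse cut whenever they get stuck, so that the same approach applies.

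\end{document}
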